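\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.4cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\kk}{\Bbbk}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\nvol}{\widehat{\operatorname{vol}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\newtheorem{headthm}{Theorem}
\renewcommand{\theheadthm}{\Alph{headthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
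\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{$F$-signatures of klt singularities in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 13A35; Secondary 13H15, 14B05.}

\begin{abstract}
We prove that the $F$-signatures of the reductions modulo $p$ of a complex klt singularity stay bounded away from zero as $p\to\infty$, which answers a question of Carvajal-Rojas, Schwede and Tucker.
In dimension $d$, their lower limit is at least the normalized volume divided by $d^d\,d!$.
Conversely, a normal singularity whose $F$-signatures do not tend to zero is of klt type.
The main tool is a ``Volume = Multiplicity formula'' whose error term does not depend on $p$.
\end{abstract}

\maketitle

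\section{Introduction}

The $F$-signature $s(R)$ is one of the basic numerical invariants of a local ring of characteristic $p>0$.
It goes back to Smith--Van den Bergh \cite{SVdB} and Huneke--Leuschke \cite{HL}, and its existence as a limit is a theorem of Tucker \cite{Tu}.
It is positive exactly when $R$ is strongly $F$-regular \cite{AL}, and then its reciprocal bounds the order of the local \'etale fundamental group \cite{CST}.
Accounts of the theory, including its extension to pairs, can be found in \cite{BST,PT}.

\medskip

The counterparts of strongly $F$-regular rings over $\CC$ are the Kawamata log terminal (klt) singularities.
Their reductions modulo $p\gg0$ are strongly $F$-regular \cite{Ha,MS,Ta}, and so each of these reductions has positive $F$-signature.
Carvajal-Rojas, Schwede and Tucker \cite{CST} asked whether these numbers have a positive lower bound that is \emph{independent of $p$}.

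\medskip

To our knowledge, a positive answer was available only for special classes of singularities.
For finite quotient singularities and toric singularities the $F$-signature does not depend on $p\gg0$ (see \cite{HL,VK}).
Limits of $F$-signatures of diagonal hypersurfaces and of simple singularities are studied in \cite{CSTZ,CR}.
Takagi--Yamaguchi \cite{TY} treated reductive quotient singularities.
Liu--Pande \cite{LP}, who state the question as a conjecture, proved it for three-dimensional singularities that are not weakly exceptional and for cones over smooth hypersurfaces of very low degree.

\medskip

In this paper we answer the question for all klt pairs, with an explicit bound, and we prove a converse.
The strategy has a parallel in the work of Cid-Ruiz and Monta\~no \cite{CM} on mixed multiplicities.
There, a graded family of ideals is replaced by the powers of one of its members, and statements about single ideals are carried back to the family by a ``Volume = Multiplicity formula'' (for one family, see also \cite{ELS,Cu}).
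Our families live in rings of varying characteristic, so we need to prove a version of this formula that is uniform in $p$.
The two main results are described next.

\medskip
\noindent
\emph{1.1 -- A lower bound for klt singularities.}
Let $(X,\Delta)$ be a complex klt pair of dimension $d\ge1$ and let $x\in X$ be a closed point with maximal ideal $\mm$.
The \emph{normalized volume} of Li \cite{Li} is a positive real number which, by a theorem of Liu \cite{Liu}, is given by
\begin{equation}\label{eq_nvol}
\nvol(x,X,\Delta)\;=\;\inf\big\{\lct(X,\Delta;\fa)^d\,e(\fa)\;\big|\;\fa \text{ is $\mm$-primary}\big\}
\end{equation}
(see \cite{LLX} for both facts in the case of pairs).
Choose a model of $(X,\Delta,x)$ over a finitely generated $\ZZ$-algebra $A\subset\CC$.
For a closed point $z\in\Spec(A)$ of residue characteristic $p$, let $(R_z,\Delta_z)$ be the localization at $x$ of the geometric fiber over $z$.
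We write $I_1(R_z,\Delta_z)$ for its first Frobenius splitting ideal (see Setup~\ref{setup_pair}).

\begin{headthm}[Theorem~\ref{thm_klt}]\label{thmA}
With the notation above, for every $\varepsilon>0$ there is a dense open set $U\subset\Spec(A)$ such that
$$
s(R_z,\Delta_z)\;\ge\;\frac{\nvol(x,X,\Delta)}{d^d\,d!}-\varepsilon
\qquad\text{and}\qquad
\frac{e\big(I_1(R_z,\Delta_z)\big)}{p^d}\;\ge\;\frac{\nvol(x,X,\Delta)}{d^d}-\varepsilon
$$
for all closed points $z\in U$.
\end{headthm}

In the other direction, $\nvol(x,X,\Delta)/d!$ is an asymptotic upper bound for the $F$-signatures; this is essentially due to Liu (see \cite[\S 6]{LLX} and Proposition~\ref{prop_upper}).
Hence, in large characteristic, the normalized volume determines the $F$-signature up to a factor that depends only on $d$.

The constant $d^d\,d!$ has appeared before.
Li, Liu and Xu \cite[\S 6]{LLX} asked whether the analogue of \eqref{eq_nvol} defined with $F$-pure thresholds converges to the normalized volume, and by an inequality of Liu recorded there, this would imply the first bound of Theorem~\ref{thmA}.
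We obtain that bound without answering their question, and we do not know whether the factor $d!$ can be removed.
The second bound is optimal, since at a smooth point with $\Delta=0$ one has $I_1=\mm^{[p]}$ and $\nvol=d^d$.

\medskip
\noindent
\emph{1.2 -- A characterization of singularities of klt type.}
Now let $X$ be any normal complex variety, not necessarily $\QQ$-Gorenstein.
One says that $x\in X$ is of \emph{klt type} if $(X,\Delta)$ is klt near $x$ for some effective $\QQ$-divisor $\Delta$.

\begin{headthm}[Theorem~\ref{thm_general}]\label{thmB}
For a closed point $x$ of a normal complex variety $X$, the following conditions are equivalent:
\begin{enumerate}[\rm (a)]
\item $x\in X$ is of klt type.
\item For some $\varepsilon>0$, one has $s(R_z)\ge\varepsilon$ for all closed points $z$ of a dense open subset of $\Spec(A)$.
\item For some $\varepsilon>0$, one has $s(R_z)\ge\varepsilon$ for a Zariski dense set of closed points $z\in\Spec(A)$.
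\end{enumerate}
\end{headthm}

The local form of a question of Schwede and Smith \cite{SS} asks whether (a) already follows from the positivity of $s(R_z)$ for general $z$.
Theorem~\ref{thmB} does not decide this, but it shows that in any counterexample the $F$-signatures must tend to zero.

\medskip
\noindent
\emph{1.3 -- Notation and outline.}
Length and Hilbert--Samuel multiplicity are denoted by $\lambda(-)$ and $e(-)$.
For an ideal $J$, we write $\overline{J}$ for its integral closure and $J^{[q]}$ for its Frobenius power, where $q=p^e$ with $e\ge 1$ unless stated otherwise.
For a Weil divisor $D$ on the spectrum of a normal domain $R$, the fractional ideal $R(D)$ consists of $0$ and of the rational functions $g$ with $\dv(g)+D\ge0$.

In Section~\ref{sec_stable} we prove the uniform ``Volume = Multiplicity formula''.
Theorems~\ref{thmA} and~\ref{thmB} are proved in Section~\ref{sec_main}, and Section~\ref{sec_conseq} records some consequences.

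\section{Stable ideals}\label{sec_stable}

In this section we work in a fixed characteristic and keep track of all constants.
We attach a graded family to an ideal that is preserved by enough derivations.
Theorem~\ref{thm_main} shows that the ideal is well approximated by the powers of a member of this family whose index does not depend on $p$.

\begin{setup}\label{setup_p}
Let $\kk$ be an algebraically closed field of characteristic $p>0$.
Let $(R,\mm)$ be the local ring of a closed point on a normal $\kk$-variety of dimension $d\ge1$, and let $L$ be its field of fractions.
We fix the following data:
\begin{enumerate}[\rm (i)]
\item a separating transcendence basis $y_1,\ldots,y_d\in R$ of $L$ over $\kk$, with dual derivations $\partial_1,\ldots,\partial_d$ of $L$;
\item a non-zero element $c\in R$ such that $c\,\partial_i(R)\subset R$ for all $i$;
\item a positive integer $\nu$ such that $\mm$ is generated by $\nu$ elements and $\lambda\big(R/(\mm^j+cR)\big)\le\nu j^{d-1}$ for all $j\ge1$.
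\end{enumerate}
Set $\gamma:=c^{2d}$ and $\Lambda:=\{0,\ldots,p-1\}^d$.
The monomials $y^\alpha$ with $\alpha\in\Lambda$ form a basis of $L$ over $L^p$, so every $G\in L$ has a unique expansion
\begin{equation}\label{eq_expansion}
G=\sum_{\alpha\in\Lambda}\pi_\alpha(G)^p\,y^\alpha .
\end{equation}
The maps $\pi_\alpha\colon L\to L$ are additive and satisfy $\pi_\alpha(g^pG)=g\,\pi_\alpha(G)$.
\end{setup}

Let $Q$ be an ideal that contains $\mm^j$.
Repeated use of the exact sequence $0\to R/(Q:c)\to R/Q\to R/(Q+cR)\to0$ gives
\begin{equation}\label{eq_colon}
\lambda(R/Q)\;\le\;\lambda\big(R/(Q:c^a)\big)+a\,\nu j^{d-1}\qquad\text{for all }a\in\NN.
\end{equation}

\begin{definition}
Assume Setup~\ref{setup_p}.
An ideal $J\subset R$ is \emph{stable} if $c\,\partial_i(J)\subset J$ for all $i$.
\end{definition}

The unit ideal is stable, and by the Leibniz rule so is every power of a stable ideal.
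On a smooth variety, an ideal preserved by all derivations is a Frobenius power by Cartier descent \cite[Theorem 5.1]{Ka} (cf.\ \cite{BMS}).
The next lemma is a version of this fact with denominators.

\begin{lemma}\label{lem_descent}
Assume Setup~\ref{setup_p} and let $\alpha\in\Lambda$.
\begin{enumerate}[\rm (i)]
\item If $J$ is stable and $G\in J$, then $\gamma\pi_\alpha(G)\in R$ and $\big(\gamma\pi_\alpha(G)\big)^p\in J$.
\item For every Weil divisor $D$ we have $\gamma\pi_\alpha\big(R(pD)\big)\subset R(D)$ and $\gamma^{2q}R(qD)\subset R(D)^{[q]}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) We first check that $c^{2|\beta|}\partial^\beta G\in J$ for all $\beta\in\NN^d$.
If $G':=c^{2|\beta|}\partial^\beta G$ lies in $J$, then so does
$$
c^{2|\beta|+2}\,\partial_i\partial^\beta G\;=\;c\cdot c\,\partial_i(G')-2|\beta|\cdot c\,\partial_i(c)\cdot G',
$$
and the claim follows by induction.

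The operator $\sum_{\beta\in\Lambda}(-y)^\beta\partial^\beta/\beta!$ is $L^p$-linear.
By the binomial theorem, it fixes $1$ and kills the other monomials with exponent in $\Lambda$.
Applying it to $\partial^\alpha G/\alpha!$ and using $\partial_i^p=0$, we get
$$
\pi_\alpha(G)^p\;=\sum_{\beta\in\Lambda,\ \alpha+\beta\in\Lambda}\frac{(-y)^\beta}{\alpha!\,\beta!}\,\partial^{\alpha+\beta}G .
$$
In this sum $|\alpha+\beta|\le dp$, hence $\big(\gamma\pi_\alpha(G)\big)^p=c^{2dp}\pi_\alpha(G)^p\in J$.
Since $R$ is normal, $\gamma\pi_\alpha(G)\in R$.

(ii) Let $\fp$ be a prime of height one and $u$ a uniformizer of $R_\fp$.
By (i) we have $\gamma\pi_\alpha(R)\subset R$.
The rule $\pi_\alpha(g^pG)=g\,\pi_\alpha(G)$ then gives $\gamma\pi_\alpha(u^{pj}R_\fp)\subset u^jR_\fp$ for all $j\in\ZZ$, which proves the first inclusion.
Together with \eqref{eq_expansion}, it yields $\gamma^pR(pD)\subset R(D)^{[p]}$ for every $D$.
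By induction $\gamma^{p+p^2+\cdots+q}R(qD)\subset R(D)^{[q]}$, and the exponent is at most $2q$.
\end{proof}

The point of the following construction is that the factor $\gamma^p$ does not grow with $n$.

\begin{proposition}\label{prop_family}
Assume Setup~\ref{setup_p} and let $J$ be a stable ideal with $\mm^{[p]}\subset J\subset\mm$.
Then the ideals
$$
\fb_n:=\{g\in R\mid g^p\in J^n\}
$$
form a graded family, and for all $n\ge1$ we have
$$
\mm^n\subset\fb_n\subset\mm\qquad\text{and}\qquad\gamma^pJ^n\subset\fb_n^{[p]}\subset J^n .
$$
\end{proposition}
\begin{proof}
The inclusions $\fb_n\fb_m\subset\fb_{n+m}$ and $\fb_n^{[p]}\subset J^n$ hold by definition.
The hypothesis on $J$ gives $\fb_1=\mm$, so $\mm^n\subset\fb_n\subset\mm$.
If $G\in J^n$, then Lemma~\ref{lem_descent}(i), applied to the stable ideal $J^n$, shows that $\gamma\pi_\alpha(G)\in\fb_n$ for all $\alpha$.
Thus $\gamma^pG\in\fb_n^{[p]}$ by \eqref{eq_expansion}.
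\end{proof}

We need the Brian\c{c}on--Skoda theorem in the following form.
If $R$ is strongly $F$-regular, then it is Cohen--Macaulay and all its ideals are tightly closed.
By \cite[Theorem 5.4]{HH}, every ideal $\fq$ generated by a system of parameters then satisfies
\begin{equation}\label{eq_BS}
\overline{\fq^{\,k}}\subset\fq^{\,k-d+1}\qquad\text{for all }k\ge d .
\end{equation}
Since $\kk$ is infinite, every $\mm$-primary ideal has a reduction of this kind.

We can now state the uniform ``Volume = Multiplicity formula''.

\begin{theorem}\label{thm_main}
Assume Setup~\ref{setup_p} and that $R$ is strongly $F$-regular.
Let $J$ and $\{\fb_n\}_{n\in\NN}$ be as in Proposition~\ref{prop_family}, and set $C:=4d\cdot d!\cdot\nu$.
Then the following statements hold for every $n\ge1$:
\begin{enumerate}[\rm (i)]
\item $\displaystyle 0\;\le\;\frac{e(\fb_n)}{n^d}-\frac{e(J)}{p^d}\;\le\;\frac{C}{n}$.
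\smallskip
\item If $p>dn$, then $\displaystyle\Big(1-\frac{dn}{p}\Big)^d\,\frac{e(\fb_n)}{n^d}\;\le\;\frac{d!\,\lambda(R/J)}{p^d}+\frac{C}{n}$.
\smallskip
\item $\fb_n^{\lceil dp/n\rceil}\subset J$.
\end{enumerate}
\end{theorem}
\begin{proof}
(i) The ideal $\fb_n^{[p]}$ is a reduction of $\fb_n^p$ and is contained in $J^n$.
So $p^de(\fb_n)\ge n^de(J)$, which is the first inequality.
For $k\ge1$, the ideal $\fb_n^{pk}$ contains both $\gamma^{pk}J^{nk}$ and $\mm^{npk}$.
Hence \eqref{eq_colon} gives
$$
\lambda\big(R/\fb_n^{pk}\big)\;\le\;\lambda\big(R/J^{nk}\big)+2dpk\cdot\nu\,(npk)^{d-1}.
$$
Multiplying by $d!/(npk)^d$ and letting $k\to\infty$, we obtain the second inequality.

(ii) Set $k:=\lfloor p/n\rfloor\ge d$, $a:=\lceil p/n\rceil\le2p/n$ and $Q:=\overline{\fb_n^k}$.
For $G\in J$ we have
$$
(\gamma^aG)^n\in\gamma^pJ^n\subset\fb_n^p\subset(\fb_n^k)^n,
$$
and therefore $\gamma^aJ\subset Q$.
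Moreover, $Q\supset\mm^{nk}\supset\mm^p$.
By \eqref{eq_colon},
\begin{equation}\label{eq_Q_upper}
\lambda(R/Q)\;\le\;\lambda(R/J)+2da\,\nu p^{d-1}\;\le\;\lambda(R/J)+\frac{4d\nu\,p^d}{n}.
\end{equation}
Let $\fq$ be a reduction of $\fb_n$ generated by a system of parameters.
Then $Q\subset\fq^{\,k-d+1}$ by \eqref{eq_BS}.
As $R$ is Cohen--Macaulay, it follows that
\begin{equation}\label{eq_Q_lower}
\lambda(R/Q)\;\ge\;\lambda\big(R/\fq^{\,k-d+1}\big)\;=\;e(\fb_n)\binom{k}{d}\;\ge\;\frac{e(\fb_n)}{d!}\Big(\frac pn-d\Big)^d .
\end{equation}
To finish, we compare \eqref{eq_Q_upper} with \eqref{eq_Q_lower} and multiply by $d!/p^d$.

(iii) Set $k:=\lceil dp/n\rceil$.
From $\fb_n^p\subset\overline{J^n}$ we get $(\fb_n^k)^n\subset\fb_n^{dp}\subset\overline{J^{dn}}$, and so $\fb_n^k\subset\overline{J^d}$.
Applying \eqref{eq_BS} to a reduction of $J$ gives $\overline{J^d}\subset J$.
\end{proof}

\section{$F$-signatures of reductions modulo $p$}\label{sec_main}

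In this section we apply Theorem~\ref{thm_main} to the first splitting ideal.
The properties of splitting ideals that we need come first.

\subsection{Splitting ideals}
In this subsection the characteristic is still fixed.

\begin{setup}\label{setup_pair}
Assume Setup~\ref{setup_p}, and let $\Delta$ be an effective $\QQ$-divisor on $\Spec(R)$ with coefficients less than one.
Suppose that $c=c_0^2$, where $c_0\in R$ vanishes along the support of $\Delta$ and $c_0\partial_i(R)\subset R$ for all $i$.
For $q=p^e$, set $M_e:=R(\lfloor q\Delta\rfloor)^{1/q}\subset L^{1/q}$ and
$$
I_e=I_e(R,\Delta):=\big\{g\in R\;\big|\;\varphi(g^{1/q})\in\mm\text{ for all }\varphi\in\Hom_R(M_e,R)\big\}.
$$
This is an ideal, and $I_e\supset\mm^{[q]}\supset\mm^{\nu q}$.
\end{setup}

The $F$-signature of the pair is
$$
s(R,\Delta)=\lim_{e\to\infty}\frac{\lambda(R/I_e)}{q^d},
$$
and $s(R):=s(R,0)\ge s(R,\Delta)$.
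The existence of the limit is proved in \cite{BST} for the ideals $I_e'$ defined with $\lceil(q-1)\Delta\rceil$ in place of $\lfloor q\Delta\rfloor$.
The change of rounding is harmless.
Indeed, $\lfloor q\Delta\rfloor\le\lceil(q-1)\Delta\rceil\le\lfloor q\Delta\rfloor+\dv(c)$ gives $I_e\subset I'_e\subset(I_e:c)$, so by \eqref{eq_colon} the two colengths differ by $O(q^{d-1})$.

Recall that a pair $(R,\Delta')$ is \emph{strongly $F$-regular} if for every non-zero $w\in R$ there are $q$ and an $R$-linear map $\varphi\colon R(\lceil(q-1)\Delta'\rceil)^{1/q}\to R$ with $\varphi(w^{1/q})=1$.

Part (i) of the next lemma reflects the known relation between Frobenius splittings and differential operators (see \cite{Sm,BJN}).
Part (iii) follows the convergence arguments of \cite{Tu,PT}.

\begin{lemma}\label{lem_splitting}
Assume Setup~\ref{setup_pair}. Then:
\begin{enumerate}[\rm (i)]
\item $I_1$ is a stable ideal.
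\item $I_1^{[q/p]}\subset I_e$ for all $e\ge1$. In particular, $I_1\subset\mm$ if $(R,\Delta)$ is strongly $F$-regular.
\item $\displaystyle s(R,\Delta)\;\ge\;\frac{\lambda(R/I_1)}{p^d}-\frac{(2d+1)\nu^d}{p-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) At a prime $\fp$ of height one, the derivation $c_0\partial_i$ preserves $R_\fp$ and lowers the order of any element of $L$ by at most one.
As $c_0$ vanishes along $\Delta$, the derivation $\theta:=c\,\partial_i$ preserves $R(\lfloor p\Delta\rfloor)$.
It is $R^p$-linear, so $G^{1/p}\mapsto\theta(G)^{1/p}$ is an $R$-linear endomorphism of $M_1$.
Composing it with the maps $M_1\to R$ shows that $\theta(I_1)\subset I_1$.

(ii) We have $M_1\subset M_e$ and $(g^{q/p})^{1/q}=g^{1/p}$, so the inclusion follows by restricting maps from $M_e$ to $M_1$.
If $(R,\Delta)$ is strongly $F$-regular, then $1\notin I_e$ for some $e$, and hence $1\notin I_1$.

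(iii) For $\alpha\in\Lambda$, set $\rho_\alpha(G):=c\gamma\pi_\alpha(G)=\gamma\pi_\alpha(c^pG)$.
Since $\lfloor pq\Delta\rfloor\le p\lfloor q\Delta\rfloor+p\dv(c)$, Lemma~\ref{lem_descent}(ii) shows that $\rho_\alpha$ sends $R(\lfloor pq\Delta\rfloor)$ to $R(\lfloor q\Delta\rfloor)$.
It also sends $R$ to $R$.
Thus $G^{1/pq}\mapsto\rho_\alpha(G)^{1/q}$ is an $R$-linear map $M_{e+1}\to M_e$, and it follows that $\rho_\alpha(I_{e+1})\subset I_e$.
We obtain a map
$$
(\rho_\alpha)_{\alp\in\Lambda}\colon\;R/I_{e+1}\longrightarrow(R/I_e)^{\oplus p^d}
$$
that is $p^{-1}$-linear over the perfect field $\kk$.
It sends $\sum_\alpha g_\alpha^py^\alpha$ to $(c^{2d+1}g_\alpha)_\alpha$, so its image contains $c^{2d+1}(R/I_e)^{\oplus p^d}$.
By \eqref{eq_colon},
$$
\lambda(R/I_{e+1})\;\ge\;p^d\,\lambda\big(R/(I_e:c^{2d+1})\big)\;\ge\;p^d\Big(\lambda(R/I_e)-(2d+1)\nu^dq^{d-1}\Big).
$$
We conclude by dividing by $(pq)^d$ and adding these inequalities over $e\ge1$.
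\end{proof}

Next, we observe that $I_1$ cannot contain a small power of an ideal with mild singularities.

\begin{lemma}\label{lem_noncontain}
Assume Setup~\ref{setup_pair}.
Let $\fb$ be an ideal generated by $\ell$ elements, $t>0$ a rational number, $N\ge t$ an integer, and $0\neq h\in\fb^N$.
If $\big(R,\Delta+\frac tN\dv(h)\big)$ is strongly $F$-regular, then $\fb^k\not\subset I_1$ for every $k\in\NN$ with $k+\ell\le tp$.
\end{lemma}
\begin{proof}
Write $\Delta':=\Delta+\frac tN\dv(h)$, and take $q$ and $\varphi$ as in the definition of strong $F$-regularity for $w:=ch^2$.
Set $j:=\lceil tq/N\rceil$.
For $0\neq G\in R(\lfloor q\Delta\rfloor)$ we have
$$
\dv(wh^{-j}G)+(q-1)\Delta'\;\ge\;\big(\dv(c)-\Delta\big)+\Big(2-j+\frac{(q-1)t}{N}\Big)\dv(h)\;\ge\;0 .
$$
So $G^{1/q}\mapsto\varphi\big((wh^{-j}G)^{1/q}\big)$ is an $R$-linear map $M_e\to R$.
It sends $(h^j)^{1/q}$ to $1$, and hence $h^j\notin I_e$.
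On the other hand, $Nj\ge tq\ge(k+\ell)q/p$, so by the pigeonhole principle
$$
h^j\in\fb^{(k+\ell)q/p}\subset(\fb^k)^{[q/p]}.
$$
By Lemma~\ref{lem_splitting}(ii), this rules out $\fb^k\subset I_1$.
\end{proof}

The last lemma is the computation by which Hara and Watanabe \cite{HW} compare Frobenius splittings with discrepancies.
Let $\omega:=dy_1\wedge\cdots\wedge dy_d$, and let $K$ be the canonical divisor that it defines on $\Spec(R)$.

\begin{lemma}\label{lem_valuation}
Assume Setup~\ref{setup_pair} and let $g\in R\setminus I_e$.
Let $E$ be a prime divisor on a smooth variety with function field $L$, and suppose that the local ring of $E$ contains $R$.
Then there is a non-zero $u\in R\big((1-q)K-\lfloor q\Delta\rfloor\big)$ such that
$$
\ord_E(ug)\;<\;q\big(\ord_E(\omega)+1\big).
$$
\end{lemma}
\begin{proof}
Let $\mathrm{Tr}^e$ be the $e$-th iterate of the Cartier operator on rational $d$-forms.
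By duality for the Frobenius map, every element of $\Hom_R(M_e,R)$ has the form $G^{1/q}\mapsto\mathrm{Tr}^e(uG\omega)/\omega$ with $u\in R\big((1-q)K-\lfloor q\Delta\rfloor\big)$.
So, for some such $u$, the form $\mathrm{Tr}^e(ug\omega)$ is the product of $\omega$ and a unit of $R$.
In particular, it has order $a:=\ord_E(\omega)\ge0$ along $E$.
The operator $\mathrm{Tr}^e$ preserves regular forms and is $q^{-1}$-linear, so it sends forms of order at least $q(a+1)$ to forms of order at least $a+1$.
Therefore $\ord_E(ug)+a<q(a+1)$.
\end{proof}

\subsection{The klt case}
We now let the characteristic vary.

\begin{setup}\label{setup_zero}
Let $X=\Spec(T)$ be a normal affine complex variety of dimension $d\ge1$, and let $x\in X$ be a closed point with maximal ideal $\mm$.
Let $\Delta$ be an effective $\QQ$-divisor with coefficients less than one.
Fix a model $(T_A,\mm_A,\Delta_A)$ over a finitely generated $\ZZ$-subalgebra $A\subset\CC$, with $T_A/\mm_A=A$.
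For a closed point $z\in\Spec(A)$, let $\kk$ be an algebraic closure of its residue field and let $p$ be its characteristic.
We denote by $(R_z,\mm_z)$ the localization of $T_A\otimes_A\kk$ at the ideal generated by $\mm_A$, and by $\Delta_z$ the induced divisor.
\end{setup}

\begin{remark}\label{rem_enlarge}
Let $A\subset A'\subset\CC$ with $A'$ finitely generated.
By Chevalley's theorem, the image of a dense open set $U'\subset\Spec(A')$ contains a dense open subset of $\Spec(A)$.
Every geometric closed point of the latter lifts to one of $U'$.
For this reason we may enlarge $A$ freely in the proofs below.
\end{remark}

\begin{lemma}\label{lem_uniform}
Assume Setup~\ref{setup_zero}.
After enlarging $A$, there are $y_1,\ldots,y_d,c_0\in T_A$ and an integer $\nu$ with which every $(R_z,\Delta_z)$ satisfies Setup~\ref{setup_pair}.
We can also arrange that $X$ is smooth outside $V(c)$, and that $\dv(c)\ge K\ge0$ on $X$ and on every fiber, where $c=c_0^2$ and $K$ is the divisor of $\omega=dy_1\wedge\cdots\wedge dy_d$.
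\end{lemma}
\begin{proof}
Choose a transcendence basis $y_1,\ldots,y_d\in T$ of the function field of $X$.
As $T$ is finitely generated, there is a non-zero $c_0\in T$ such that each $\theta_i:=c_0\partial_i$ preserves $T$.
Replacing $c_0$ by a multiple, we may assume that $\dv(c_0)\ge K$ and that $c_0$ vanishes at $x$, along $\Delta$, and on the singular locus.
Enlarge $A$ so that these data are defined over $A$ and the geometric fibers are normal varieties of dimension $d$ on which $c_0\neq0$.
We may also assume that the above relations between divisors hold on the fibers.

On a fiber we have $\theta_i(y_j)=c_0\delta_{ij}$, so $dy_1,\ldots,dy_d$ are linearly independent.
Hence the $y_i$ form a separating transcendence basis, and $\theta_i=c_0\partial_i$.
By generic freeness, we may assume that each graded piece of $\operatorname{gr}_{\mm_A}(T_A/cT_A)$ is free over $A$.
Then every $R_z/cR_z$ has the Hilbert--Samuel function of the $(d-1)$-dimensional ring $T_\mm/cT_\mm$.
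Since $\mm_z$ is generated by the generators of $\mm_A$, a single $\nu$ works for all $z$.
\end{proof}

We use the following theorem of Takagi \cite[Corollary 3.4]{Ta}, which builds on \cite{Ha,MS}:
\emph{given a model of a klt pair, the fibers over the closed points of some dense open subset of the base are strongly $F$-regular.}
The same then holds for the geometric fibers, because the residue fields are finite.
In the next proposition we apply this theorem to all the ideals that contain a fixed power of the maximal ideal.
Bounded families of ideals are used in a similar way in the study of normalized volumes \cite{Bl,BL}.

\begin{proposition}\label{prop_bounded}
Assume Setup~\ref{setup_zero} and that $(X,\Delta)$ is klt.
Fix $n\ge1$ and a rational number $t>0$.
There is a dense open set $U\subset\Spec(A)$ with the following property.
If $z\in U$ is a closed point and $\fb\subset R_z$ is an ideal such that
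$$
\mm_z^n\subset\fb\subset\mm_z\qquad\text{and}\qquad t^d\,e(\fb)<\nvol(x,X,\Delta),
$$
then $\big(R_z,\Delta_z+\frac tN\dv(h)\big)$ is strongly $F$-regular for some integer $N>t$ and some non-zero $h\in\fb^N$.
\end{proposition}
\begin{proof}
Let $w_1,\ldots,w_r$ be the monomials of degrees $1,\ldots,n-1$ in a finite set of generators of $\mm_A$.
Take variables $u_{ij}$ for $1\le i,j\le r$, and set
$$
P:=\Spec\big(A[u_{ij}]\big),\qquad
\mathfrak B:=\mm_A^n\,T_A[u_{ij}]+\Big(\sum_{j=1}^ru_{ij}w_j\;\Big|\;1\le i\le r\Big).
$$
Every ideal $\fb$ with $\mm_z^n\subset\fb\subset\mm_z$ is the specialization of $\mathfrak B$ at a $\kk$-point of $P$ over $z$.
By Noetherian induction, it suffices to prove the following for each integral closed subscheme $W=\Spec(B)$ of $P$: after shrinking $\Spec(A)$, the assertion holds for the ideals given by the points of a dense open subset of $W$.

If $W$ does not dominate $\Spec(A)$, we remove the closure of its image.
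Otherwise $A\subset B$, and we can embed $B$ into $\CC$ as an $A$-algebra.
Let $\fb_\CC\subset T$ be the resulting $\mm$-primary ideal.
For each $j$, the quotient of $T_A\otimes_AB$ by $\mathfrak B^j$ is a finite $B$-module.
So $\lambda(R_z/\fb^j)\ge\lambda(T/\fb_\CC^j)$ for every ideal $\fb$ given by a point of $W$, and hence $e(\fb)\ge e(\fb_\CC)$.
There is thus nothing to prove unless $t^de(\fb_\CC)<\nvol(x,X,\Delta)$.

In that case $t<\lct(X,\Delta;\fb_\CC)$ by \eqref{eq_nvol}.
Fix $N>t$, and let $h$ be a product of $N$ general linear combinations of generators of $\fb_\CC$.
By Bertini's theorem on a log resolution of $(X,\Delta,\fb_\CC)$, the pair $\big(X,\Delta+\frac tN\dv(h)\big)$ is klt.
Choose a finitely generated $B$-algebra $B'\subset\CC$ that contains the coefficients of these linear combinations.
By Takagi's theorem, at the closed points of a dense open subset of $\Spec(B')$ the reduction of $h$ is non-zero and the reduction of the pair is strongly $F$-regular.
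As in Remark~\ref{rem_enlarge}, the $\kk$-points of a dense open subset of $W$ lift to that set, and this completes the proof.
\end{proof}

We have all the ingredients for the first main result.

\begin{theorem}\label{thm_klt}
Assume Setup~\ref{setup_zero} and that $(X,\Delta)$ is klt, and set $V:=\nvol(x,X,\Delta)$.
For every $\varepsilon>0$ there is a dense open set $U\subset\Spec(A)$ such that
$$
s(R_z,\Delta_z)\;\ge\;\frac{V}{d^d\,d!}-\varepsilon
\qquad\text{and}\qquad
\frac{e\big(I_1(R_z,\Delta_z)\big)}{p^d}\;\ge\;\frac{V}{d^d}-\varepsilon
$$
for all closed points $z\in U$.
\end{theorem}
\begin{proof}
Take $\nu$ from Lemma~\ref{lem_uniform} and $C$ from Theorem~\ref{thm_main}.
Fix a rational number $0<\eta<1$ and an integer $n\ge C/\eta$, and set
$$
t:=\frac{d+\eta}{n},\qquad\ell:=\binom{n+\nu}{\nu}.
$$
Every ideal of $R_z$ that contains $\mm_z^n$ is generated by at most $\lambda(R_z/\mm_z^{n+1})\le\ell$ elements.
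Let $U$ be the open set given by Proposition~\ref{prop_bounded} for $n$ and $t$.
By Takagi's theorem, we can shrink $U$ so that $(R_z,\Delta_z)$, and hence $R_z$, is strongly $F$-regular for all closed points $z\in U$.
After inverting finitely many primes, we also have
$$
p>dn,\qquad\Big\lceil\frac{dp}{n}\Big\rceil+\ell\le tp,\qquad\Big(1-\frac{dn}{p}\Big)^d\ge1-\eta,\qquad\frac{(2d+1)\nu^d}{p-1}\le\eta .
$$

Fix a closed point $z\in U$ and let $J:=I_1(R_z,\Delta_z)$.
By Lemma~\ref{lem_splitting}, $J$ is stable and $\mm_z^{[p]}\subset J\subset\mm_z$.
Let $\fb_n$ be the ideal of Proposition~\ref{prop_family}, so that $\mm_z^n\subset\fb_n\subset\mm_z$.
If we had $t^de(\fb_n)<V$, then Proposition~\ref{prop_bounded} and Lemma~\ref{lem_noncontain} would give $\fb_n^{\lceil dp/n\rceil}\not\subset J$.
This contradicts Theorem~\ref{thm_main}(iii), and therefore
$$
\frac{e(\fb_n)}{n^d}\;\ge\;\frac{V}{(d+\eta)^d}.
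$$
Now Theorem~\ref{thm_main}(i),(ii) and Lemma~\ref{lem_splitting}(iii) yield
$$
\frac{e(J)}{p^d}\;\ge\;\frac{V}{(d+\eta)^d}-\eta
\qquad\text{and}\qquad
s(R_z,\Delta_z)\;\ge\;\frac{(1-\eta)V}{(d+\eta)^d\,d!}-2\eta .
$$
Both claims follow by taking $\eta$ small enough.
\end{proof}

\subsection{The general case}
In this subsection $X$ is only assumed to be normal.
The relevant graded family is now $\{R_z(-mK)\}_{m\in\NN}$, which need not be Noetherian.
Once more we replace it by one member whose index is independent of $p$.
This is made possible by Lemma~\ref{lem_descent}(ii), a containment in the spirit of \cite{HH02}.
The boundary is then constructed as in \cite{dFH}.

\begin{theorem}\label{thm_general}
Assume Setup~\ref{setup_zero} with $\Delta=0$.
Then conditions {\rm (a)}, {\rm (b)} and {\rm (c)} of Theorem~\ref{thmB} are equivalent.
\end{theorem}
\begin{proof}
Suppose that (a) holds.
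After shrinking $X$, there is a klt pair $(X,\Delta')$, and $s(R_z)\ge s(R_z,\Delta'_z)$.
So (b) follows from Theorem~\ref{thm_klt} and the positivity of the normalized volume.
It is clear that (b) implies (c).

Suppose that (c) holds, and take $c$, $\nu$, $\omega$ and $K$ from Lemma~\ref{lem_uniform}.
Set $\delta:=\varepsilon/(2\nu^d)$, fix an integer $m\ge2$ with $m>4d/\delta$, and let $\fa:=T(-mK)\subset T$.
Choose a resolution $\sigma\colon Y\to X$ that is an isomorphism outside $V(c)$, such that $\sigma^{-1}(V(c))=\bigcup_iE_i$ is a simple normal crossing divisor and $\fa\mathcal O_Y$ is invertible.
Set
$$
a_i:=\ord_{E_i}(\omega),\qquad b_i:=\ord_{E_i}(\fa),\qquad v_i:=\ord_{E_i}(c).
$$
We claim that
\begin{equation}\label{eq_claim}
\frac{b_i}{m}<a_i+1\qquad\text{whenever }x\in\sigma(E_i).
\end{equation}

Enlarge $A$ so that the resolution, the prime divisors $E_i$, the relations $x\in\sigma(E_i)$ and the numbers $a_i,b_i,v_i$ are preserved on all geometric fibers.
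Since reflexivity is preserved on general fibers, we may also assume that $\fa$ reduces to $R_z(-mK)$.
By (c) and Remark~\ref{rem_enlarge}, there is a closed point $z$ with $s(R_z)\ge\varepsilon$.
Write $R=R_z$ and $j:=\lfloor\delta q\rfloor$.
If $c^j\in I_e$, then \eqref{eq_colon} gives $\lambda(R/I_e)\le j\nu^dq^{d-1}\le\varepsilon q^d/2$.
Hence $c^j\notin I_e$ for $q\gg0$.

Fix $i$ with $x\in\sigma(E_i)$, and let $E$ be the reduction of $E_i$.
Its local ring contains $R$.
For $q\gg0$, Lemma~\ref{lem_valuation} provides a non-zero $u\in R((1-q)K)$ such that
\begin{equation}\label{eq_u_upper}
\ord_E(u)+jv_i<q(a_i+1).
\end{equation}
As $\dv(c)\ge K$, we have $(uc)^m\in R(-qmK)$.
So $c^{4dq}(uc)^m\in R(-mK)^{[q]}$ by Lemma~\ref{lem_descent}(ii), and this gives
\begin{equation}\label{eq_u_lower}
qb_i\le m\ord_E(u)+(4dq+m)v_i .
\end{equation}
From \eqref{eq_u_upper} and \eqref{eq_u_lower} we obtain
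$$
\frac{b_i}{m}\;<\;a_i+1-\Big(\frac{j-1}{q}-\frac{4d}{m}\Big)v_i .
$$
The expression in parentheses tends to $\delta-4d/m>0$, which proves \eqref{eq_claim}.

Finally, let $h\in T$ be a general linear combination of generators of $\fa$, and set $\Delta':=\frac1m\dv(h)-K$.
This divisor is effective and $K+\Delta'$ is $\QQ$-Cartier.
By Bertini's theorem, the divisor of $h$ on $Y$ is $H+\sum_ib_iE_i$, where $H+\sum_iE_i$ is reduced with simple normal crossings.
With $K_Y=\sum_ia_iE_i$, we have
$$
\sigma^*(K+\Delta')=K_Y+\frac1mH+\sum_i\Big(\frac{b_i}{m}-a_i\Big)E_i .
$$
By \eqref{eq_claim}, the last two terms have coefficients less than one over a neighborhood of $x$.
Thus $(X,\Delta')$ is klt near $x$.
\end{proof}

\section{Comparison with the normalized volume}\label{sec_conseq}

We close by combining the preceding results with an upper bound.
The latter is essentially Liu's (see \cite[\S 6]{LLX}), and we include a proof for pairs.

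\begin{proposition}\label{prop_upper}
Assume Setup~\ref{setup_zero} and that $(X,\Delta)$ is klt.
For every $\varepsilon>0$, we have $s(R_z,\Delta_z)\le\nvol(x,X,\Delta)/d!+\varepsilon$ for all closed points $z$ of a dense open subset of $\Spec(A)$.
\end{proposition}
\begin{proof}
Take the data of Lemma~\ref{lem_uniform}, and write $r(K+\Delta)=\dv(f)$ near $x$, with $r\ge1$.
Let $\fa$ be an $\mm$-primary ideal with log canonical threshold $t$.
Some divisor $E$ on a log resolution satisfies
$$
\ord_E(\omega)+1-\tfrac1r\ord_E(f)=t\ord_E(\fa)>0 .
$$
Enlarge $A$ so that these data and the multiplicity $e(\fa)$ are preserved on all geometric fibers.
Let $g\in R_z\setminus I_e$ and take $u$ as in Lemma~\ref{lem_valuation}.
Then $\dv(uc^2)\ge q(K+\Delta_z)$, that is, $(uc^2)^r\in f^qR_z$.
It follows that $\ord_E(g)<qt\ord_E(\fa)+2\ord_E(c)$.
Hence $I_e$ contains a power of the reduction of $\fa$ with exponent $qt+O(1)$, and so $s(R_z,\Delta_z)\le t^de(\fa)/d!$.
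We conclude by \eqref{eq_nvol}.
\end{proof}

When the singularity is defined over $\QQ$, the reductions are indexed by the primes $p\gg0$, and the results take the following form.

\begin{corollary}\label{cor_Q}
Assume Setup~\ref{setup_zero}, with $X$, $x$ and $\Delta$ defined over $\QQ$.
\begin{enumerate}[\rm (i)]
\item If $(X,\Delta)$ is klt, then
$$
\frac{\nvol(x,X,\Delta)}{d^d\,d!}\;\le\;\liminf_{p\to\infty}s(R_p,\Delta_p)\;\le\;\limsup_{p\to\infty}s(R_p,\Delta_p)\;\le\;\frac{\nvol(x,X,\Delta)}{d!}.
$$
\item If $x\in X$ is of klt type, then $\liminf_{p\to\infty}s(R_p)>0$. Otherwise, $\lim_{p\to\infty}s(R_p)=0$.
\end{enumerate}
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm_klt}, Proposition~\ref{prop_upper} and Theorem~\ref{thm_general} to a model over $\ZZ[1/N]$ for a suitable $N$.
\end{proof}

\begin{example}
Let $X$ be the affine cone over a smooth hypersurface $Z\subset\mathbb P^d$ of degree $a\le d$ defined over $\QQ$, with $d\ge2$, and let $x$ be the vertex.
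Then $X$ is klt, so $\liminf_{p\to\infty}s(R_p)>0$ in the whole Fano range.
If $Z$ is K-semistable, then $\nvol(x,X)=a(d+1-a)^d$ by \cite{LX}, and Corollary~\ref{cor_Q} gives
$$
\liminf_{p\to\infty}s(R_p)\;\ge\;\frac{a\,(d+1-a)^d}{d^d\,d!}.
$$
\end{example}

\begin{thebibliography}{99}

\bibitem{AL} I. M. Aberbach and G. J. Leuschke, \emph{The $F$-signature and strong $F$-regularity}, Math. Res. Lett. \textbf{10} (2003).

\bibitem{BMS} M. Blickle, M. Musta\c{t}\u{a}, and K. E. Smith, \emph{Discreteness and rationality of $F$-thresholds}, Michigan Math. J. \textbf{57} (2008).

\bibitem{BST} M. Blickle, K. Schwede, and K. Tucker, \emph{$F$-signature of pairs and the asymptotic behavior of Frobenius splittings}, Adv. Math. \textbf{231} (2012).

\bibitem{Bl} H. Blum, \emph{Existence of valuations with smallest normalized volume}, Compos. Math. \textbf{154} (2018).

\bibitem{BL} H. Blum and Y. Liu, \emph{The normalized volume of a singularity is lower semicontinuous}, J. Eur. Math. Soc. \textbf{23} (2021).

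\bibitem{BJN} H. Brenner, J. Jeffries, and L. N\'u\~nez-Betancourt, \emph{Quantifying singularities with differential operators}, Adv. Math. \textbf{358} (2019).

\bibitem{CSTZ} A. Caminata, S. Shideler, K. Tucker, and F. Zerman, \emph{$F$-signature functions of diagonal hypersurfaces}, preprint (2024).

\bibitem{CST} J. Carvajal-Rojas, K. Schwede, and K. Tucker, \emph{Fundamental groups of $F$-regular singularities via $F$-signature}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{51} (2018).

\bibitem{CR} J. Castillo-Rey, \emph{Limit $F$-invariants of the simple singularities and the Fermat hypersurfaces}, arXiv:2609.39133.

\bibitem{CM} Y. Cid-Ruiz and J. Monta\~no, \emph{Mixed multiplicities of graded families of ideals}, J. Algebra \textbf{590} (2022).

\bibitem{Cu} S. D. Cutkosky, \emph{Asymptotic multiplicities of graded families of ideals and linear series}, Adv. Math. \textbf{264} (2014).

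\bibitem{dFH} T. de Fernex and C. D. Hacon, \emph{Singularities on normal varieties}, Compos. Math. \textbf{145} (2009).

\bibitem{ELS} L. Ein, R. Lazarsfeld, and K. E. Smith, \emph{Uniform approximation of Abhyankar valuation ideals in smooth function fields}, Amer. J. Math. \textbf{125} (2003).

\bibitem{Ha} N. Hara, \emph{A characterization of rational singularities in terms of injectivity of Frobenius maps}, Amer. J. Math. \textbf{120} (1998).

\bibitem{HW} N. Hara and K.-i. Watanabe, \emph{$F$-regular and $F$-pure rings vs.\ log terminal and log canonical singularities}, J. Algebraic Geom. \textbf{11} (2002).

\bibitem{HH} M. Hochster and C. Huneke, \emph{Tight closure, invariant theory, and the Brian\c{c}on--Skoda theorem}, J. Amer. Math. Soc. \textbf{3} (1990).

\bibitem{HH02} M. Hochster and C. Huneke, \emph{Comparison of symbolic and ordinary powers of ideals}, Invent. Math. \textbf{147} (2002).

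\bibitem{HL} C. Huneke and G. J. Leuschke, \emph{Two theorems about maximal Cohen--Macaulay modules}, Math. Ann. \textbf{324} (2002).

\bibitem{Ka} N. M. Katz, \emph{Nilpotent connections and the monodromy theorem: applications of a result of Turrittin}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{39} (1970).

\bibitem{Li} C. Li, \emph{Minimizing normalized volumes of valuations}, Math. Z. \textbf{289} (2018).

\bibitem{LLX} C. Li, Y. Liu, and C. Xu, \emph{A guided tour to normalized volume}, Geometric analysis, Progr. Math., vol. 333, Birkh\"auser, 2020.

\bibitem{LX} C. Li and C. Xu, \emph{Stability of valuations and Koll\'ar components}, J. Eur. Math. Soc. \textbf{22} (2020).

\bibitem{Liu} Y. Liu, \emph{The volume of singular K\"ahler--Einstein Fano varieties}, Compos. Math. \textbf{154} (2018).

\bibitem{LP} Y. Liu and S. Pande, \emph{On positivity of the limit $F$-signature}, preprint.

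\bibitem{MS} V. B. Mehta and V. Srinivas, \emph{A characterization of rational singularities}, Asian J. Math. \textbf{1} (1997).

\bibitem{PT} T. Polstra and K. Tucker, \emph{$F$-signature and Hilbert--Kunz multiplicity: a combined approach and comparison}, Algebra Number Theory \textbf{12} (2018).

\bibitem{SS} K. Schwede and K. E. Smith, \emph{Globally $F$-regular and log Fano varieties}, Adv. Math. \textbf{224} (2010).

\bibitem{Sm} K. E. Smith, \emph{The $D$-module structure of $F$-split rings}, Math. Res. Lett. \textbf{2} (1995).

\bibitem{SVdB} K. E. Smith and M. Van den Bergh, \emph{Simplicity of rings of differential operators in prime characteristic}, Proc. London Math. Soc. \textbf{75} (1997).

\bibitem{Ta} S. Takagi, \emph{An interpretation of multiplier ideals via tight closure}, J. Algebraic Geom. \textbf{13} (2004).

\bibitem{TY} S. Takagi and T. Yamaguchi, \emph{Uniform positivity of $F$-signature under reduction modulo $p$}, preprint (2025).

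\bibitem{Tu} K. Tucker, \emph{$F$-signature exists}, Invent. Math. \textbf{190} (2012).

\bibitem{VK} M. Von Korff, \emph{$F$-signature of affine toric varieties}, preprint (2011).

\end{thebibliography}

\end{document}
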